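\documentclass{amsart}
\usepackage{amssymb}
\title{Measurable cardinals and Arhangel'skii's problem on Lindel\"of spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{problem}{{\bf Problem}}

\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\gd}{{\sf G}_{\delta}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cont}{\mathfrak{c}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\cat}{{}^{\frown}}

\begin{document}

\begin{abstract}
If a measurable cardinal is consistent, then it is consistent with GCH that every Hausdorff Lindel\"of space whose points are $\gd$ sets has cardinality at most $2^{\aleph_0}$. For Hausdorff spaces this removes the indestructibility hypothesis from a theorem of Scheepers, and it shows that Arhangel'skii's problem is independent of ZFC. We also prove in ZFC that the corresponding inequality for arbitrary Lindel\"of degree and pseudocharacter is false.
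\end{abstract}
\maketitle

A \emph{points $\gd$ space} is one in which every one-element set is an intersection of countably many open sets. Arhangel'skii \cite{Arh} showed that first countable Hausdorff Lindel\"of spaces have at most $2^{\aleph_0}$ points, and asked whether the same holds for all Hausdorff Lindel\"of points $\gd$ spaces. Without the Hausdorff axiom it does not, by examples of Juh\'asz \cite{Juh}. Consistent regular counterexamples were forced by Shelah \cite{Sh} and Gorelic \cite{Gor}, and were derived from combinatorial principles by Dow \cite{Dow} and Usuba \cite{Us1}. Whether a positive answer is consistent has remained open; see \cite[Section 4]{Tall2}.

The known positive results restrict either the cardinality or the space. Shelah \cite{Sh} and Tall \cite{Tall1} used large cardinals to exclude counterexamples of certain cardinalities below $2^{\aleph_1}$. Tall also considered \emph{indestructibly} Lindel\"of spaces, those which are Lindel\"of in every countably closed forcing extension, and bounded their size using a supercompact cardinal. Scheepers reduced the hypothesis:

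\begin{theorem}[Scheepers \cite{Sch}]\label{scheepers}
Relative to a measurable cardinal, it is consistent that CH holds and no indestructibly Lindel\"of points $\gd$ space has more than $\aleph_1$ points.
\end{theorem}

Kada \cite{Kada} simplified the proof, and Tall and Usuba \cite{TU} extended the theorem to indestructibly Lindel\"of spaces of pseudocharacter $\le\aleph_1$. In this paper we show that for Hausdorff spaces indestructibility can be dropped, with the same large cardinal and in the same model.

\begin{theorem}\label{headline}
Relative to a measurable cardinal, it is consistent that GCH holds and no Hausdorff Lindel\"of points $\gd$ space has more than $\aleph_1$ points.
\end{theorem}

In fact, in this model no Hausdorff Lindel\"of space can be partitioned into more than $\aleph_1$ many $\gd$ sets. There are similar models with a larger continuum.

Section 1 treats systems of filters, which take the place of the ideals of \cite{Sch}. Section 2 describes the forcing and constructs a pair of ultrafilters with a symmetry property; this is the main new ingredient. The main result, Theorem \ref{main}, is proved in Section 3, and Section 4 draws the consequences, among them Theorem \ref{headline}. Section 5 shows that the result does not extend to higher cardinals: in ZFC there is a zero-dimensional Hausdorff space $X$ with $|X|>2^{L(X)\psi(X)}$. Section 6 contains remarks and open problems.

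\section{Filter systems and $\gd$ sets.}

All filters are proper. In a partially ordered set, $q'\le q$ means that $q'$ is the stronger condition.

Let $\kappa$ be an infinite cardinal and $Q$ a partially ordered set. A \emph{filter system} on $Q$ is a family $(\cF_q:q\in Q)$ of filters on $\kappa$ such that $\cF_q\subseteq\cF_{q'}$ whenever $q'\le q$. It is \emph{decisive} if for all $q\in Q$ and $A\subseteq\kappa$,
\[
 A\notin\cF_q\ \Longrightarrow\ \kappa\setminus A\in\cF_{q'}\mbox{ for some }q'\le q.
\]
In a decisive system, therefore, each $A$ is \emph{decided} by densely many $q$, in the sense that $\cF_q$ contains $A$ or $\kappa\setminus A$.

\begin{lemma}\label{extend}
For each filter system $(\cF_q:q\in Q)$ there is a decisive filter system $(\cE_q:q\in Q)$ with $\cF_q\subseteq\cE_q$ for all $q$.
\end{lemma}
\pf By Zorn's lemma, enlarge the given system to a system $(\cE_q:q\in Q)$ which is maximal under coordinatewise inclusion. Suppose that $\kappa\setminus A\notin\cE_{q'}$ for all $q'\le q$. Adjoining $A$ to $\cE_{q'}$ for every $q'\le q$ generates a filter system, so $A\in\cE_q$ by maximality. \epf

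The next lemma is a version of the basic lemma on ideals and $\gd$ sets in \cite{Sch}.

\begin{lemma}\label{dense}
Let $Q$ be countably closed, and let $(\cF_q:q\in Q)$ be a decisive system of $\sigma$-complete filters containing the cofinite subsets of $\kappa$. Let $X\supseteq\kappa$ be a space and let $K\subseteq X$ be a $\gd$ set with $K\cap\kappa$ finite. Then
\[
 D(K)=\{q\in Q:\kappa\setminus U\in\cF_q\mbox{ for some open }U\supseteq K\}
\]
is dense in $Q$.
\end{lemma}
\pf Write $K=\bigcap_{n<\omega}U_n$ with each $U_n$ open. Below any condition there is a $q$ deciding all the sets $U_n\cap\kappa$. They cannot all belong to $\cF_q$, since their intersection is finite. Hence $q\in D(K)$. \epf

If $X\supseteq\kappa$ is a space and $u$ is an ultrafilter on $\kappa$, a point $x\in X$ is a \emph{limit} of $u$ if $O\cap\kappa\in u$ for each open $O\ni x$. In a Hausdorff space $u$ has at most one limit. This will be our only use of the Hausdorff axiom.

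\begin{lemma}\label{closures}
Let $X\supseteq\kappa$ be a Lindel\"of space, let $u_0$ and $u_1$ be ultrafilters on $\kappa$, and let $K\subseteq X$ be a $\gd$ set containing every limit of $u_0$ and every limit of $u_1$. Then there are sets $A_0\supseteq A_1\supseteq\cdots$ in $u_0\cap u_1$ with $\bigcap_{n<\omega}\overline{A_n}\subseteq K$.
\end{lemma}
\pf Each point of $X\setminus K$ has an open neighborhood $O$ such that $O\cap\kappa$ is in neither ultrafilter. As $X\setminus K$ is an ${\sf F}_{\sigma}$ set, it is covered by a sequence $O_0,O_1,\dots$ of open sets with this property. Put $A_n=\kappa\setminus(O_0\cup\dots\cup O_n)$. \epf

\section{The L\'evy collapse and pairs of ultrafilters.}

In Sections 2 and 3, $\nu$ is a regular uncountable cardinal, $\kappa>\nu$ is measurable, and $\theta\ge\kappa$ is a cardinal. Put $\lambda_\beta=\max\{\beta,2\}$ for $\beta<\kappa$, and $\lambda_\beta=2$ for $\kappa\le\beta<\theta$. Let $\PP$ be the product of the trees ${}^{<\nu}\lambda_\beta$, $\beta<\theta$, with supports of size $<\nu$. Thus a condition $p$ assigns to each $\beta<\theta$ a sequence $p(\beta)\in{}^{<\nu}\lambda_\beta$, its \emph{support} $\{\beta:p(\beta)\neq\emptyset\}$ has size $<\nu$, and conditions are ordered by coordinatewise extension.

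For $\theta=\kappa$ this is a presentation of the L\'evy collapse ${\rm Col}(\nu,{<}\kappa)$. The further coordinates add Cohen subsets of $\nu$ and are not needed for Theorem \ref{headline}. We use the following standard facts. The forcing $\PP$ is weakly homogeneous, has the $\kappa$-chain condition, and makes $\kappa$ the successor of $\nu$. Each decreasing sequence of length $<\nu$ has an infimum, its coordinatewise union, so $\PP$ adds no sequences of length $<\nu$ of ground model sets. We write $p\wedge p'$ for the infimum of two compatible conditions.

The following lemma is the usual generic embedding argument; compare \cite{GJM} and \cite{Sch}.

\begin{lemma}\label{system}
In $V$ there is a partially ordered set $\QQ$, with a largest element and with infima of all decreasing sequences of length $<\nu$, such that $\PP$ forces the following: $\QQ$ carries a decisive system $(\cF_q:q\in\QQ)$ of $\sigma$-complete filters containing the cofinite subsets of $\kappa$.
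\end{lemma}
\pf Let $j:V\to M$ be the ultrapower embedding given by a normal measure on $\kappa$. Since $M$ is closed under $\kappa$-sequences, $j(\PP)$ is, in $V$, a product of trees indexed by $j(\theta)$ with supports of size $<\nu$. The tree at coordinate $j(\beta)$ is ${}^{<\nu}\lambda_\beta$, and $j(p)$ is obtained from $p$ by moving each coordinate $\beta$ to $j(\beta)$. Thus $j(\PP)\cong\PP\times\QQ$, where $\QQ$ is the part of the product indexed by $j(\theta)\setminus j[\theta]$.

Let $G$ be $\PP$-generic over $V$, and $H$ be $\QQ$-generic over $V[G]$. Then $G\times H$ gives a $j(\PP)$-generic filter $G^*$ over $M$ which contains $j[G]$. So $j$ extends to an elementary embedding $j^*:V[G]\to M[G^*]$ (see \cite[Proposition 9.1]{Cum}). In $V[G]$ define
\[
 \cF_q=\{A\subseteq\kappa: q\Vdash_{\QQ}\kappa\in j^*(A)\}.
\]
These filters form a decisive system by the properties of the forcing relation. They are $\sigma$-complete and contain the cofinite sets because $j^*$ has critical point $\kappa$. \epf

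Note that $\QQ$ is still countably closed after forcing with $\PP$.

For the rest of this section we work in $V$ and fix the following data.
\begin{itemize}
\item A set $Q\subseteq\QQ$ of size $<\kappa$ which contains the largest element and is closed under infima of decreasing sequences of length $<\nu$.
\item A set $I\subseteq\theta$, and an infinite ordinal $\beta\in\kappa\setminus I$ with $\beta\ge|Q|$.
\item A $\PP$-name $(\dot\cE_c:c\in Q)$ for a decisive filter system on $Q$.
\end{itemize}
Choose a surjection $e:\beta\to Q$ and define $\rho:{}^{<\nu}\beta\to Q$ by recursion. Let $\rho(\emptyset)$ be the largest element. Let $\rho(\sigma\cat\xi)$ be $e(\xi)$ if $e(\xi)\le\rho(\sigma)$, and $\rho(\sigma)$ otherwise. At limit lengths take infima. For $p\in\PP$ put $\pi(p)=\rho(p(\beta))$. Then $\pi:\PP\to Q$ preserves order and depends only on the coordinate $\beta$. Moreover:
\begin{equation}\label{steer}
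\begin{minipage}{0.85\textwidth}
If $c\in Q$ and $c\le\pi(p)$, then there is $p'\le p$ which differs from $p$ only at the coordinate $\beta$ and has $\pi(p')=c$.
\end{minipage}
\end{equation}

Call $(p_0,p_1)$ a \emph{twin pair below $p$} if $p_0,p_1\le p$ and $p_0\rest I=p_1\rest I$. Given names $\dot A_0,\dot A_1$ for subsets of $\kappa$, say that the twin pair \emph{accepts} $(\dot A_0,\dot A_1)$ if
\[
 p_0\Vdash\dot A_0\in\dot\cE_{\pi(p_1)}\quad\mbox{and}\quad p_1\Vdash\dot A_1\in\dot\cE_{\pi(p_0)}.
\]
So each of the two conditions forces its own set to be large at the place in $Q$ determined by the other. Acceptance is preserved when $p_0$ and $p_1$ are extended to another twin pair.

\begin{lemma}\label{pair}
There are $\PP$-names $\dot u_0,\dot u_1$ for ultrafilters on $\kappa$ such that:
\begin{enumerate}
\item[(a)] If $p\Vdash\dot A\in\dot u_0\cap\dot u_1$, then some twin pair below $p$ accepts $(\dot A,\dot A)$.
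\item[(b)] Each $p\in\PP$ forces $\dot\cE_{\pi(p)}\subseteq\dot u_0\cap\dot u_1$.
\end{enumerate}
\end{lemma}
\pf Identify names for subsets of $\kappa$ when they are forced to be equal, so that they form a set. Call $(\dot A_0,\dot A_1)$ \emph{good} if for every $p$ it is accepted by some twin pair below $p$. The pair $(\check\kappa,\check\kappa)$ is good. By Zorn's lemma there is a maximal family $\cM$ of good pairs which contains $(\check\kappa,\check\kappa)$ and is closed under coordinatewise intersection. If $(\dot A_0,\dot A_1)\in\cM$, then by goodness no condition forces $\dot A_0$ or $\dot A_1$ to be empty. Hence the $i$-th coordinates of the members of $\cM$ are forced to generate a filter. Let $\dot u_i$ name it.

We show that $\dot u_0$ names an ultrafilter; the argument for $\dot u_1$ is symmetric. Let $\dot B$ name a subset of $\kappa$. First observe:
\begin{quote}
$(*)$ Each twin pair extends to a twin pair $(p_0',p_1')$ such that $p_0'$ forces $\dot B\in\dot\cE_{\pi(p_1')}$, or $p_0'$ forces $\kappa\setminus\dot B\in\dot\cE_{\pi(p_1')}$.
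\end{quote}
Indeed, given $(p_0,p_1)$, decisiveness provides $p_0'\le p_0$ and $c\le\pi(p_1)$ in $Q$ such that $p_0'\Vdash\dot B\in\dot\cE_c$ or $p_0'\Vdash\kappa\setminus\dot B\in\dot\cE_c$. Extend $p_1$ on $I$ so that it agrees there with $p_0'$. Then use (\ref{steer}) to extend it at the coordinate $\beta\notin I$ to a $p_1'$ with $\pi(p_1')=c$.

Let $D$ be the set of $p\in\PP$ for which there is $(\dot A_0',\dot A_1')\in\cM$ such that no twin pair below $p$ accepts $(\dot A_0'\cap\dot B,\dot A_1')$. The set $D$ is open. Let $\dot B^*$ name $\kappa\setminus\dot B$ if the generic filter meets $D$, and $\dot B$ otherwise. We claim that $(\dot A_0\cap\dot B^*,\dot A_1)$ is good for each $(\dot A_0,\dot A_1)\in\cM$. Let $p\in\PP$ be given.

If no extension of $p$ is in $D$, then $p\Vdash\dot B^*=\dot B$. Since $p\notin D$, some twin pair below $p$ accepts $(\dot A_0\cap\dot B,\dot A_1)$, as required.

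Otherwise take $p'\le p$ in $D$, with witness $(\dot A_0',\dot A_1')\in\cM$. Then $p'\Vdash\dot B^*=\kappa\setminus\dot B$. Some twin pair below $p'$ accepts $(\dot A_0\cap\dot A_0',\dot A_1\cap\dot A_1')$. Extend it as in $(*)$. The first alternative of $(*)$ contradicts the choice of the witness. So the second holds, and the extended pair accepts $(\dot A_0\cap\dot B^*,\dot A_1)$.

This proves the claim. By maximality $(\dot B^*,\check\kappa)\in\cM$, so it is forced that $\dot B$ or its complement is in $\dot u_0$.

For (a), choose $p'\le p$ and $(\dot A_0,\dot A_1)\in\cM$ with $p'\Vdash\dot A_0\cup\dot A_1\subseteq\dot A$. A twin pair below $p'$ which accepts $(\dot A_0,\dot A_1)$ also accepts $(\dot A,\dot A)$.

If (b) fails, say for $\dot u_0$, then there are $p'\le p$, a name $\dot A$ and $(\dot A_0,\dot A_1)\in\cM$ such that $p'$ forces $\dot A\in\dot\cE_{\pi(p)}$ and $\dot A\cap\dot A_0=\emptyset$. Let $(p_0,p_1)$ be a twin pair below $p'$ accepting $(\dot A_0,\dot A_1)$. Since $\pi(p_1)\le\pi(p)$, the condition $p_0$ forces the disjoint sets $\dot A$ and $\dot A_0$ into the filter $\dot\cE_{\pi(p_1)}$. This is a contradiction. \epf

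\begin{lemma}\label{scheme}
Suppose it is forced that $\dot A_n\in\dot u_0\cap\dot u_1$ for each $n<\omega$. Then there are a condition $r$ with support contained in $I$, and conditions $p_s$, $s\in{}^{<\omega}2$, with supports disjoint from $I$, such that for all $n<\omega$, $s\in{}^n2$ and $i<2$ we have $p_{s\cat i}\le p_s$ and
\begin{equation}\label{cross}
 r\wedge p_{s\cat i}\Vdash\dot A_n\in\dot\cE_{\pi(p_{s\cat(1-i)})}.
\end{equation}
\end{lemma}
\pf List ${}^{<\omega}2$ as $s_0,s_1,\dots$, with each sequence preceded by its proper initial segments. Let $r_0$ and $p_\emptyset$ be the trivial condition. At step $k$, let $n$ be the length of $s_k$, and use Lemma \ref{pair}(a) to find a twin pair below $r_k\wedge p_{s_k}$ which accepts $(\dot A_n,\dot A_n)$. Let $r_{k+1}$ be the common part of its two members on $I$, and let $p_{s_k\cat0}$ and $p_{s_k\cat1}$ be their parts outside $I$. Passing to these parts does not change the values of $\pi$. Finally let $r$ be the infimum of the $r_k$. \epf

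\section{The cardinality of Hausdorff Lindel\"of points $\gd$ spaces.}

\begin{theorem}\label{main}
After forcing with $\PP$, every partition of a Hausdorff Lindel\"of space into $\gd$ sets has at most $\nu$ members. In particular, every Hausdorff Lindel\"of points $\gd$ space has cardinality at most $\nu$.
\end{theorem}

The proof in \cite{Sch} produces a cover with no countable subcover in a further forcing extension, which is why indestructibility is needed there. We produce such a cover in the model itself. We attach two sequences of sets, given by Lemma \ref{closures}, to each point of the Cantor set. Compactness of the Cantor set turns these sequences into an open cover, and Lemma \ref{scheme} prevents a countable subcover.

\medskip
\pf Suppose not. By homogeneity it is then forced that there is a counterexample. So there are names for a Hausdorff Lindel\"of space $X$ and for a partition of $X$ into at least $\kappa$ nonempty $\gd$ sets, which we call \emph{pieces}. We may assume it is forced that $\kappa\subseteq X$ and that each piece contains at most one element of $\kappa$. Fix also a name $(\dot\cF_q:q\in\QQ)$ for the system of Lemma \ref{system}.

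\medskip
\noindent{\bf Step 1: A chain of models.} Work in $V$, and let $\chi$ be a sufficiently large regular cardinal. We build a continuous increasing chain $(N_\alpha:\alpha<\kappa)$ of elementary submodels of $H(\chi)$, each of size $<\kappa$. We require that $N_0$ contain $\nu,\kappa,\theta,\PP,\QQ$ and the names above, that $N_\alpha\cap\kappa$ be an ordinal, and that $N_{\alpha+1}$ contain $N_\alpha$ and all sequences of length $<\nu$ from $N_\alpha$. This is possible as $\kappa$ is inaccessible. Any element of $N_\alpha$ of size $<\kappa$ is a subset of $N_\alpha$.

Let $S_0=\{\alpha<\kappa:{\rm cf}(\alpha)=\nu\}$. For $\alpha\in S_0$ the model $N_\alpha$ is closed under sequences of length $<\nu$. Put
\[
 Q_\alpha=\QQ\cap N_\alpha,\qquad I_\alpha=\theta\cap N_\alpha.
\]
A condition of $\PP$ belongs to $N_\alpha$ if and only if its support is contained in $I_\alpha$.

At a stage $\alpha\in S_0$, once $N_\alpha$ is known, choose the following objects and put them into $N_{\alpha+1}$.
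\begin{enumerate}
\item[(i)] An ordinal $\beta_\alpha\in\kappa\setminus N_\alpha$ with $\beta_\alpha\ge|N_\alpha|$, and a name $(\dot\cE^\alpha_c:c\in Q_\alpha)$ for a decisive filter system on $Q_\alpha$ with $\dot\cF_c\subseteq\dot\cE^\alpha_c$ for all $c\in Q_\alpha$. Here we use Lemma \ref{extend} in the extension.
\item[(ii)] The map $\pi_\alpha$ and the names $\dot u^\alpha_0,\dot u^\alpha_1$ which Section 2 provides for $Q_\alpha$, $I_\alpha$, $\beta_\alpha$ and this system.
\item[(iii)] A name $\dot K_\alpha$ for the union of the pieces which contain a limit of $\dot u^\alpha_0$ or of $\dot u^\alpha_1$. As $X$ is Hausdorff, there are at most two such pieces. So $\dot K_\alpha$ names a $\gd$ set whose intersection with $\kappa$ is finite.
\item[(iv)] Names $\dot A^\alpha_n$, $n<\omega$, for a decreasing sequence of members of $\dot u^\alpha_0\cap\dot u^\alpha_1$ whose closures have intersection contained in $\dot K_\alpha$ (Lemma \ref{closures}).
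\item[(v)] Conditions $r^\alpha$ and $p^\alpha_s$, $s\in{}^{<\omega}2$, given by Lemma \ref{scheme} for these names.
\end{enumerate}

We will use the following consequence of the chain condition.

\medskip
\noindent{\bf Claim 1.} {\it Let $\gamma\in S_0$, let $\dot D\in N_\gamma$ name a subset of $\QQ$, and let $c\in Q_\gamma$. There is a maximal antichain of $\PP$, contained in $N_\gamma$, each member $a$ of which either forces that $\dot D$ has no element below $c$, or forces $d_a\in\dot D$ for a specific $d_a\in Q_\gamma$ with $d_a\le c$.}

\medskip
With $\QQ$ in place of $Q_\gamma$, such an antichain and such a function $a\mapsto d_a$ exist. By elementarity they can be found in $N_\gamma$. Both have size $<\kappa$, so they are subsets of $N_\gamma$. This proves Claim 1.

\medskip
\noindent{\bf Step 2: Two properties of the extension.}

\medskip
\noindent{\bf Claim 2.} {\it If $\alpha<\gamma$ are in $S_0$, it is forced that $\dot K_\alpha\cap\dot K_\gamma=\emptyset$.}

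\medskip
Let $\dot D\in N_\gamma$ name the set $D(\dot K_\alpha)$ of Lemma \ref{dense}. It is forced to be dense in $\QQ$. Given $p\in\PP$, apply Claim 1 with $c=\pi_\gamma(p)$, and choose a member $a$ of the antichain which is compatible with $p$. By density, $a$ forces $d_a\in\dot D$ for some $d_a\le c$ in $Q_\gamma$. The support of $a$ is contained in $I_\gamma$, so it omits $\beta_\gamma$, and hence $\pi_\gamma(p\wedge a)=c$. By (\ref{steer}) there is $p'\le p\wedge a$ with $\pi_\gamma(p')=d_a$. By Lemma \ref{pair}(b), $p'$ forces that for some open $U\supseteq\dot K_\alpha$,
\[
 \kappa\setminus U\in\dot\cF_{d_a}\subseteq\dot\cE^\gamma_{d_a}\subseteq\dot u^\gamma_0\cap\dot u^\gamma_1.
\]
So $p'$ forces that neither $\dot u^\gamma_0$ nor $\dot u^\gamma_1$ has a limit in $\dot K_\alpha$. Since $\dot K_\alpha$ is a union of pieces, $p'$ forces it to be disjoint from $\dot K_\gamma$. As $p$ was arbitrary, Claim 2 follows.

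\medskip
\noindent{\bf Claim 3.} {\it Let $G$ be $\PP$-generic over $V$, and work in $V[G]$. Let $\Lambda\subseteq S_0$ be countable and nonempty, and let $c\in\bigcap_{\alpha\in\Lambda}Q_\alpha$. Suppose that for each $\alpha\in\Lambda$ we have a set $B_\alpha\in\cE^\alpha_c$ which has a name in $N_{\alpha+1}$. Then $\bigcap_{\alpha\in\Lambda}B_\alpha\neq\emptyset$.}

\medskip
Enumerate $\Lambda$ increasingly as $(\alpha_\xi:\xi<\eta)$, and let $\alpha_\eta\in S_0$ lie above $\Lambda$. We construct a decreasing sequence $(d_\xi:\xi\le\eta)$ with $d_0=c$, $d_\xi\in Q_{\alpha_\xi}$, and $B_{\alpha_\xi}\in\cF_{d_{\xi+1}}$ for $\xi<\eta$.

Suppose $d_\xi$ is given and $\xi<\eta$. Write $\alpha=\alpha_\xi$. The filter $\cE^\alpha_{d_\xi}$ includes both $\cE^\alpha_c$ and $\cF_{d_\xi}$. Since it contains $B_\alpha$, we have $\kappa\setminus B_\alpha\notin\cF_{d_\xi}$. By decisiveness the set $\{q\in\QQ:B_\alpha\in\cF_q\}$ has an element below $d_\xi$. This set has a name in $N_{\alpha_{\xi+1}}$, so by Claim 1 it has an element $d_{\xi+1}\le d_\xi$ in $Q_{\alpha_{\xi+1}}$.

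At a limit $\xi$, the sequence $(d_\zeta:\zeta<\xi)$ is a countable sequence from $Q_{\alpha_\xi}$. It belongs to $V$, hence to $N_{\alpha_\xi}$. Let $d_\xi\in Q_{\alpha_\xi}$ be its infimum.

All the sets $B_\alpha$ now belong to the $\sigma$-complete filter $\cF_{d_\eta}$. This proves Claim 3.

\medskip
\noindent{\bf Step 3: Choosing the generic filter.} Return to $V$. For $\alpha\in S_0$ the pair
\[
 \bigl(r^\alpha,\ (\pi_\alpha(p^\alpha_s):s\in{}^{<\omega}2)\bigr)
\]
belongs to $N_\alpha$, and so to $N_\gamma$ for some $\gamma<\alpha$. By Fodor's lemma, and because each $N_\gamma$ has size $<\kappa$, this pair takes a constant value $(r,(c_s:s\in{}^{<\omega}2))$ on a stationary set $S\subseteq S_0$.

For $t\in{}^\omega2$ and $\alpha\in S$, let $p^\alpha_t$ be the infimum of the conditions $p^\alpha_{t\rest n}$, $n<\omega$. Its support is contained in $I_{\alpha+1}\setminus I_\alpha$, and these sets are pairwise disjoint as $\alpha$ varies. Since $2^{\aleph_0}<\kappa$, we can split $S$ into pairwise disjoint sets $S_{t,k}$ of size $\kappa$, for $t\in{}^\omega2$ and $k<2$. The support of a condition meets fewer than $\nu$ of the sets $I_{\alpha+1}\setminus I_\alpha$. Hence $\{p^\alpha_t:\alpha\in S_{t,k}\}$ is predense in $\PP$.

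Let $G$ be $\PP$-generic over $V$ with $r\in G$, and work in $V[G]$, which has the same Cantor set as $V$. For each $t$ and $k$ choose $\alpha(t,k)\in S_{t,k}$ with $p^{\alpha(t,k)}_t\in G$. These ordinals are pairwise distinct. Write $A(t,k,n)$ for $A^{\alpha(t,k)}_n$. If $t^*\neq t$ and $m$ is least with $t(m)\neq t^*(m)$, then (\ref{cross}), applied with $s=t\rest m$ and $i=t(m)$, gives
\begin{equation}\label{large}
 A(t,k,m)\in\cE^{\alpha(t,k)}_{c_{t^*\rest(m+1)}}.
\end{equation}

\medskip
\noindent{\bf Step 4: An open cover with no countable subcover.} Fix $x\in X$. For each $t\in{}^\omega2$, Claim 2 shows that $x\notin K_{\alpha(t,k)}$ for some $k<2$. By (iv) there is then an $n$ with $x\notin\overline{A(t,k,n)}$. As ${}^\omega2$ is compact, there is a finite set $E_x$ of triples $(t,k,n)$ such that
\begin{itemize}
\item $x\notin\overline{A(t,k,n)}$ for each $(t,k,n)\in E_x$, and
\item each element of ${}^\omega2$ extends $t\rest n$ for some $(t,k,n)\in E_x$.
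\end{itemize}
Thus
\[
 W_x=X\setminus\bigcup\{\overline{A(t,k,n)}:(t,k,n)\in E_x\}
\]
is an open neighborhood of $x$.

Let $C\subseteq X$ be countable and nonempty, and put $E=\bigcup_{x\in C}E_x$. Choose $t^*\in{}^\omega2$ which is not the first entry of any triple in $E$. For $t\neq t^*$ let $m(t)$ be the least $m$ with $t(m)\neq t^*(m)$. Let $c$ be the infimum of the decreasing sequence $(c_{t^*\rest n}:n<\omega)$. Then $c\in Q_\alpha$ for every $\alpha\in S$. By (\ref{large}),
\[
 A(t,k,m(t))\in\cE^{\alpha(t,k)}_c\quad\mbox{whenever }(t,k,n)\in E.
\]
Each ordinal $\alpha(t,k)$ contributes only one set to this list. So by Claim 3 there is a point $z$ which lies in all of these sets.

Now let $x\in C$. Choose $(t,k,n)\in E_x$ such that $t^*$ extends $t\rest n$. Then $m(t)\ge n$, so $z\in A(t,k,m(t))\subseteq A(t,k,n)$, and therefore $z\notin W_x$. Hence the open cover $\{W_x:x\in X\}$ has no countable subcover. This contradicts the assumption that $X$ is Lindel\"of. \epf

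\section{The continuum and the cardinality of Hausdorff Lindel\"of points $\gd$ spaces.}

\noindent{\bf Proof of Theorem \ref{headline}:} By Silver's theorem \cite{Sil} we may start with a model of GCH in which $\kappa$ is measurable. Force with $\PP$ for $\nu=\omega_1$ and $\theta=\kappa$. The L\'evy collapse preserves GCH, and Theorem \ref{main} applies. \epf

Together with the examples of Shelah and Gorelic, this shows that Arhangel'skii's problem is independent of ZFC, relative to a measurable cardinal. This holds for Hausdorff spaces and for regular spaces alike. As with the bound in \cite{Sch}, the continuum need not be small.

\begin{corollary}\label{bigc}
Assume GCH. Let $\kappa$ be measurable, and let $\nu$ and $\theta$ be regular with $\aleph_0<\nu<\kappa\le\theta$. There is a generic extension, preserving all cardinals $\le\nu$ and all cardinals $\ge\kappa$, in which $2^{\aleph_0}=\nu$, $2^{\nu}=\theta$, and every Hausdorff Lindel\"of points $\gd$ space has cardinality at most $2^{\aleph_0}$.
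\end{corollary}
\pf Add $\nu$ Cohen reals. Then $2^{\aleph_0}=\nu$, $\theta^{<\kappa}=\theta$, and $\kappa$ is still measurable \cite{LS}. Now force with $\PP$. No reals are added, and at least $\theta$ subsets of $\nu$ are added. By the $\kappa$-chain condition, $2^\nu\le\theta^{<\kappa}=\theta$ in the extension. Apply Theorem \ref{main}. \epf

Spadaro and Szeptycki \cite{SS} asked whether some compact Hausdorff space can be partitioned into $(2^{\aleph_0})^+$ many $\gd$ sets. By Theorem \ref{main}, in each of these models there is no such space, even among the Hausdorff Lindel\"of spaces.

Hajnal and Juh\'asz asked about Lindel\"of subspaces of cardinality $\aleph_1$. In \cite{Sch}, following Tall, a positive result is obtained for indestructibly Lindel\"of spaces of character $\le\aleph_1$. The same argument now works without indestructibility.

\begin{corollary}
In the model of Theorem \ref{headline}, every uncountable Hausdorff Lindel\"of space of character $\le\aleph_1$ has a Lindel\"of subspace of cardinality $\aleph_1$.
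\end{corollary}
\pf We may assume that the space has more than $\aleph_1$ points. Then some point $x$ is not a $\gd$, so every $\gd$ set containing $x$ is uncountable. Let $\{U_\xi:\xi<\omega_1\}$ be a base at $x$, and choose distinct points $x_\xi\in\bigcap_{\zeta\le\xi}U_\zeta$. Each neighborhood of $x$ contains all but countably many $x_\xi$. So $\{x\}\cup\{x_\xi:\xi<\omega_1\}$ is Lindel\"of. \epf

\section{Regarding higher Lindel\"of degree and pseudocharacter.}

Write $L(X)$ for the Lindel\"of degree of $X$, $\psi(X)$ for its pseudocharacter, and $\cont$ for $2^{\aleph_0}$. Theorem \ref{headline} makes the inequality $|X|\le2^{L(X)\psi(X)}$ consistent for Hausdorff spaces with $L(X)\psi(X)=\aleph_0$. One would like a model in which it holds for all Hausdorff spaces. There is none.

\begin{theorem}\label{zfc}
In ZFC there is a zero-dimensional Hausdorff space $X$ with $L(X)\le\cont$, $\psi(X)\le\cont$ and $|X|=2^{2^{\cont}}$.
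\end{theorem}

The method of replacing the nodes of a tree by spaces of ``colors'' comes from Dow \cite{Dow} and Usuba \cite{Us1,Us2}, who use real numbers as colors and need additional hypotheses. We use the points of $\beta\omega$, where there are no nontrivial convergent sequences.

\medskip
\pf Put $\lambda=2^{\cont}$. Recall that $\beta\omega$ is zero-dimensional, has weight $\cont$, and that its infinite closed subsets have cardinality $\lambda$ \cite[Section 3.6]{Eng}. So $\beta\omega$ has $\lambda$ countably infinite subsets, each with $\lambda$ accumulation points. By a recursion of length $\lambda$, choose pairwise disjoint sets $Y_\delta\subseteq\beta\omega$, $\delta\le\lambda$, each of which contains an accumulation point of every countably infinite subset of $\beta\omega$. Pick $y_\delta\in Y_\delta$.

Let $T={}^{\le\lambda}2$. For $t,v\in T$ let $\ell(t)$ be the length of $t$, and let $\Delta(t,v)$ be the length of the longest common initial segment of $t$ and $v$. Define
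\[
 X=\{(v,y):v\in T,\ y\in Y_{\ell(v)}\}.
\]
Then $|X|=2^\lambda$. For $t\in T$ put
\[
 X_t=\{t\}\times Y_{\ell(t)},\qquad [t]=\{(v,y)\in X:t\subseteq v\},\qquad [t]^+=[t]\setminus X_t.
\]
Define $f_t:X\to\beta\omega$ by $f_t(v,y)=y$ if $v\subseteq t$, and $f_t(v,y)=y_{\Delta(t,v)}$ otherwise. In both cases $f_t(v,y)\in Y_{\Delta(t,v)}$.

Give $X$ the coarsest topology in which every $f_t$ is continuous and $[t]$ is clopen whenever $\ell(t)$ is a successor ordinal. This topology is zero-dimensional. It is Hausdorff, since points with different first coordinates are separated by one of these clopen sets, and points of $X_t$ are separated by $f_t$. The set $[t]^+$ is clopen, being empty or equal to $[t\cat0]\cup[t\cat1]$. Because the $Y_\delta$ are disjoint, $\{(t,y)\}=f_t^{-1}[\{y\}]\setminus[t]^+$. Hence $\psi(X)\le\cont$.

The sets
\[
 B(t,\gamma,U)=\bigl(f_t^{-1}[U]\cap[t\rest\gamma]\bigr)\setminus[t]^+,
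\]
where $U\ni y$ is open and $\gamma\le\ell(t)$ is zero or a successor ordinal, form a base at $(t,y)$. To see this, let $v\in T$. If $t\subseteq v$, then $f_v$ and $f_t$ agree outside $[t]^+$. If $t\not\subseteq v$, then $f_v$ is constant on $[t\rest(\Delta(t,v)+1)]$. Also, if $\ell(v)$ is a successor, then one of the sets $B(t,\gamma,\beta\omega)$ is contained in $[v]$ or disjoint from it. In particular $X_t$ is homeomorphic to $Y_{\ell(t)}$.

Let $\mathcal{U}$ be an open cover of $X$. Call a subset of $X$ \emph{small} if it is covered by at most $\cont$ members of $\mathcal{U}$, and \emph{large} otherwise. Each $X_t$ is small, as it has weight $\le\cont$. For $\alpha<\ell(t)$ put
\[
 R(t,\alpha)=\{(v,y)\in X:\Delta(t,v)=\alpha\}.
\]
This set includes $X_{t\rest\alpha}$, and $f_t$ has the constant value $y_\alpha$ on the rest of it.

\medskip
\noindent{\bf Claim A.} {\it For each $t$, only finitely many of the sets $R(t,\alpha)$ are large.}

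\medskip
Suppose that $R(t,\alpha_n)$ is large for $\alpha_0<\alpha_1<\cdots$. Shortening $t$, we may assume $\ell(t)=\sup_n\alpha_n$. Let $y\in Y_{\ell(t)}$ be an accumulation point of $\{y_{\alpha_n}:n<\omega\}$. Some member of $\mathcal{U}$ includes a basic neighborhood $B(t,\gamma,U)$ of $(t,y)$, and $\gamma<\ell(t)$. Choose $n$ with $\alpha_n\ge\gamma$ and $y_{\alpha_n}\in U$. Then $R(t,\alpha_n)\subseteq B(t,\gamma,U)\cup X_{t\rest\alpha_n}$ is small, a contradiction.

\medskip
\noindent{\bf Claim B.} {\it Let $\xi\le\ell(t)$. If $R(t,\alpha)$ is small whenever $\xi\le\alpha<\ell(t)$, then the union $Z=[t\rest\xi]\setminus[t]$ of these sets is small.}

\medskip
We use induction on $\ell(t)$. Only the case of a limit ordinal $\ell(t)>\xi$ needs an argument. By the induction hypothesis, $Z\setminus[t\rest\gamma]$ is small for each $\gamma<\ell(t)$. Suppose that $Z$ is large. Let $P$ be the closed set of those $y\in\beta\omega$ such that $Z\cap f_t^{-1}[U]$ is large for every open $U\ni y$. Since $\beta\omega$ has weight $\cont$, the set $Z\setminus f_t^{-1}[P]$ is small. For each $y$, the set $Z\cap f_t^{-1}[\{y\}]$ lies within a single $R(t,\alpha)$ with $\alpha\ge\xi$, so it is small too. Therefore $P$ is infinite, and it contains some $y\in Y_{\ell(t)}$. Some member of $\mathcal{U}$ includes a basic neighborhood $B(t,\gamma,U)$ of $(t,y)$. But then
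\[
 Z\cap f_t^{-1}[U]\subseteq B(t,\gamma,U)\cup(Z\setminus[t\rest\gamma])
\]
is small, contrary to $y\in P$. This proves Claim B.

\medskip
Suppose now that $X=[\emptyset]$ is large. We build $t\in{}^\lambda2$ with $[t\rest\delta]$ large for all $\delta\le\lambda$. At successor steps use $[v]=X_v\cup[v\cat0]\cup[v\cat1]$. At a limit $\delta$, Claims A and B give $\xi<\delta$ with $[t\rest\xi]\setminus[t\rest\delta]$ small, so $[t\rest\delta]$ is large. In the end $[t]=X_t$ is large, which is false. Hence $X$ is small, and $L(X)\le\cont$. \epf

\section{Remarks.}

\noindent{\bf (1)} The conclusion of Theorem \ref{scheepers} also holds, with the bound $\nu$, in each model of Theorem \ref{main}, by the argument of \cite{Tall1,Sch}. Let $X\supseteq\kappa$ be a points $\gd$ space in $V[G]$, and let $H$ be $\QQ$-generic over $V[G]$. By Lemma \ref{dense}, the open sets $U$ such that $\kappa\setminus U\in\cF_q$ for some $q\in H$ cover $X$. Since $\QQ$ is countably closed, the complements in $\kappa$ of any countably many of them lie in a single $\cF_q$. So there is no countable subcover. Thus in these models a Lindel\"of points $\gd$ space with more than $\nu$ points is neither Hausdorff nor indestructible. The examples of Juh\'asz show that such spaces do exist.

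\medskip
\noindent{\bf (2)} Some large cardinal is necessary for Theorem \ref{headline}. Usuba \cite{Us1} constructed a regular Lindel\"of points $\gd$ space of cardinality $>\aleph_1$ from CH and $\square(\omega_2)$. By a theorem of Todor\v{c}evi\'c \cite{Tod}, $\square(\omega_2)$ holds unless $\omega_2$ is weakly compact in $\mathbf{L}$. So the consistency strength lies between a weakly compact and a measurable cardinal. We have not determined it exactly.

\begin{problem}
Suppose that every Hausdorff Lindel\"of points $\gd$ space has cardinality at most $2^{\aleph_0}$. Is there an inner model with a measurable cardinal?
\end{problem}

\noindent{\bf (3)} Scheepers derives his bound from a combinatorial hypothesis: there is a free $\sigma$-complete ideal $J$ on $\kappa$ for which TWO has a winning tactic in the game $G^+(J)$. In that game the players alternately choose the terms of a decreasing $\omega$-sequence of $J$-positive sets, and TWO wins if the intersection is $J$-positive. Our proof uses Lemma \ref{system} in place of this hypothesis, but Lemma \ref{pair} and Step 3 use the forcing $\PP$ itself.

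\begin{problem}
Does Scheepers' hypothesis alone imply that every Hausdorff Lindel\"of points $\gd$ space has cardinality less than $\kappa$?
\end{problem}

\end{document}
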